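\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\proj{\mathbb{P}}
\def\Oh{\mathcal{O}}
\def\mZ{\mathcal{Z}}
\def\mA{\mathcal{A}}
\def\mH{\mathcal{H}}
\def\mL{\mathcal{L}}
\def\mP{\mathcal{P}}
\def\mU{\mathcal{U}}
\def\ud{\mathrm{d}}

\title{Specialization of Periods and Computing the Cohomology of Complex Varieties in Time $d^{\Oh(n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm which computes the cohomology of an arbitrary complex projective variety, together with its Hodge and weight filtrations. For equations of degree at most $d$ in $\proj^n$ it runs in parallel polynomial time and in sequential time $d^{\Oh(n)}$ per equation. This exponent is optimal up to a constant factor. Scheiblechner's algorithm takes time $d^{\Oh(n^4)}$ and needs the variety to be smooth. Our bounds also hold for the compactly supported cohomology of any quasi-projective variety. The main theoretical ingredient recovers the top homology of a singular hypersurface complement, as a mixed Hodge structure, from the periods of forms of pole order $\Oh(n)$ on a smoothing. Generic coordinates are found by maximizing Euler characteristics.
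\end{abstract}

\noindent{\bf Mathematics Subject Classification (2020)} 14Q20, 68Q25, 14F40, 14D07, 68W30

\section{Introduction}
The Betti numbers of a variety defined by equations of degree $d$ in $n$-space are bounded by $d^{\Oh(n)}$, and it is an old question whether they can be computed in comparable time (see the survey~\cite{basu:08}). The classical approach by triangulation is double exponential in $n$. For a semialgebraic set given by $r$ polynomials, Basu~\cite{basu:06} computes the first $\ell$ Betti numbers in time $(rd)^{n^{\Oh(\ell)}}$.

Over $\C$ one can work with differential forms. The $\mathcal D$-module algorithms of~\cite{ota:99,wal:01} treat singular varieties, and those of~\cite{mov:04} find the mixed Hodge structure of certain affine hypersurfaces, but they come without single exponential bounds. Connected components can be counted in parallel polynomial time~\cite{bus:09}. The closest earlier result is due to Scheiblechner~\cite{sch:12}. He tests whether a projective variety is smooth and, if so, computes its de Rham cohomology, in parallel time $(n\log d)^{\Oh(1)}$ and sequential time $d^{\Oh(n^4)}$. He later obtained degree bounds for smooth affine varieties~\cite{sch:19}. Both papers use forms of exponential degree, and already a form of degree $d^n$ has about $d^{n^2}$ coefficients.

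In the other direction, computing Betti numbers of singular complex varieties is {\sf PSPACE}-hard~\cite{sch:07}.

\subsection{Main Result}
We remove the smoothness assumption of~\cite{sch:12}, lower the exponent from $\Oh(n^4)$ to $\Oh(n)$, and determine the mixed Hodge numbers $h^{p,q}=\dim\mathrm{Gr}_F^p\mathrm{Gr}^W_{p+q}$. The model of computation is the same.

\begin{theorem}\label{thm:main}
Let $d,r\ge2$, and let $X,Y\subseteq\proj^n$ each be given as the zero set of at most $r$ homogeneous complex polynomials of degree at most $d$. Then one can compute the cohomology $H^\bullet_c(X\setminus Y,\C)$ with its Hodge and weight filtrations, and hence all its Betti numbers and mixed Hodge numbers, in parallel time $(n\log d)^{\Oh(1)}\log r$ and sequential time $r\,d^{\Oh(n)}$.
\end{theorem}

For $Y=\emptyset$ this is the ordinary cohomology of $X$, and for smooth $X$ it is the de Rham cohomology. The variety may be singular, reducible and of mixed dimension, and the equations need not generate a radical ideal.

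The output is a finite complex of vector spaces, given by matrices, with two filtrations, given by bases. After reindexing, its homology is $H_c^\bullet(X\setminus Y,\C)$ with the filtrations $F$ and $W$. We also obtain closed differential forms which represent a basis of $H^\bullet(\proj^n\setminus X,\C)$ (Remark~\ref{rem:forms}).

The exponent is optimal up to a constant factor. The equations $x_i^d=x_0^d$ define $d^n$ points, so the output can have size $d^n$. Even if only the Betti numbers are wanted, for $d\ge n^2$ a single equation has at least $d^{n/2}$ coefficients, and the answer depends on each of them.

We do not improve the smoothness test of~\cite{sch:12}, which our algorithm does not need. Nor do we compute the rational structure, or the ordinary cohomology of varieties which are both singular and noncompact.

\subsection{Specialization of Periods}
Following the idea of the basic lemma of Beilinson and Nori~\cite{bei:87,nor:02}, we assemble the cohomology from the top relative cohomology groups of $2^{\Oh(n)}$ hypersurface complements. For a smooth hypersurface, Griffiths' theory~\cite{gri:69} describes such a group and its Hodge filtration by forms of pole order $\Oh(n)$, which span a space of dimension $d^{\Oh(n)}$. For singular hypersurfaces this description fails: the Hodge and pole order filtrations can differ even if there is just one node~\cite{dsw:09}.

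We therefore deform the hypersurface to a smooth one. This device goes back to Dwork and Christol, and Bostan, Lairez and Salvy~\cite{bls:13} use it to compute Picard-Fuchs equations in time $d^{\Oh(n)}$. Our task is to recover the cohomology of the singular member. Theorem~\ref{thm:spec} shows that a family of cycles comes from that member exactly if its periods of pole order $\Oh(n)$ extend holomorphically to it. The proof applies a theorem of Deligne and Dimca to the total space of the deformation. Together with a bound on the growth of periods, this reduces the problem to linear algebra of size $d^{\Oh(n)}$.

\section{Preliminaries}
\subsection{Basic Notations}
All (co)homology has complex coefficients. Put $s:=4n$ and $P:=\proj^n\times\proj^{s-1}$, with coordinates $x_0,\ldots,x_n$ and $y_1,\ldots,y_s$. We write $z_\nu$ for any of these variables and set $\theta_\nu:=z_\nu\,\partial/\partial z_\nu$.

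A {\em face} $\sigma=(I,J)$ consists of nonempty sets $I\subseteq\{0,\ldots,n\}$ and $J\subseteq\{1,\ldots,s\}$. It determines the subvariety $P_\sigma=\proj^I\times\proj^J$ on which all other variables vanish. When $\sigma$ is understood, we put
$$a:=|I|-1,\qquad b:=|J|-1,\qquad m:=a+b=\dim\sigma.$$
The faces $\tau\le\sigma$ of dimension $m-1$ are the {\em facets} of $\sigma$, and $\partial\subseteq P_\sigma$ is their union. There are $2^{\Oh(n)}$ faces.

For a form $\Phi$ of bidegree $(d,1)$ we consider the affine variety $U_\sigma=U_\sigma(\Phi):=P_\sigma\setminus\mZ(\Phi)$, its boundary $\partial U_\sigma:=U_\sigma\cap\partial$, and the space
$$T_\sigma(\Phi):=H^m(U_\sigma,\partial U_\sigma).$$

\subsection{Relative de Rham Cohomology}\label{ss:deRham}
The sheaf $\Omega^q_\sigma:=\Omega^q_{P_\sigma}(\log\partial)(-\partial)$ consists of the regular $q$-forms whose pullbacks to all facets vanish. The torus invariant forms trivialize $\Omega^q(\log\partial)$, so $\Omega_\sigma^q$ is a direct sum of copies of $\Oh(-a-1,-b-1)$. Let $\omega_\sigma$ be the wedge product of the logarithmic differentials of the coordinates in one standard affine chart of $P_\sigma$.

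For $k\ge1$ let $A_k=A_k^\sigma$ be the space of functions $p/\Phi^k$ on $U_\sigma$, where $p$ is a form of bidegree $(kd,k)$ in the variables of $\sigma$ which is divisible by each of them. Put $A_0:=0$ and $A:=\bigcup_kA_k$. For $k=\Oh(n)$ we have
$$\dim A_k\le\binom{kd+n}{n}\binom{k+s-1}{s-1}=d^{\Oh(n)}.$$
Since $U_\sigma$ is affine, the algebraic de Rham theorem shows that $u\mapsto u\omega_\sigma$ induces
\begin{equation}\label{eq:top}
T_\sigma(\Phi)\simeq A\Big/\sum_\nu\theta_\nu A.
\end{equation}

Let $\tau$ be the facet $z_\nu=0$. The contraction $\iota_{\theta_\nu}\omega_\sigma$ restricts to $\epsilon\,\omega_\tau$ with an explicit sign $\epsilon$. Given $u=p/\Phi^k\in A_k^\tau$, let $\tilde u$ be the same expression read on $U_\sigma$. The form $\epsilon\,\tilde u\,\iota_{\theta_\nu}\omega_\sigma$ is regular, and it restricts to $u\omega_\tau$ on $U_\tau$ and to zero on the other facets. Differentiating it, we see that the connecting homomorphism is
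\begin{equation}\label{eq:delta}
\delta\colon T_\tau(\Phi)\to T_\sigma(\Phi),\qquad u\mapsto\epsilon\,\theta_\nu\tilde u\in A^\sigma_{k+1}.
\end{equation}
Different expressions for $u$ change $\tilde u$ only by an element of $A^\sigma$. Moreover,
\begin{equation}\label{eq:facets}
\bigoplus_{\tau\text{ facet}}T_\tau(\Phi)\stackrel{\delta}{\longrightarrow}T_\sigma(\Phi)\longrightarrow H^m(U_\sigma)\longrightarrow0
\end{equation}
is exact. Indeed, $A\omega_\sigma$ is the space of all regular $m$-forms, and each regular $(m-1)$-form is a sum of forms $\tilde u\,\iota_{\theta_\nu}\omega_\sigma$ and a section of $\Omega_\sigma^{m-1}$.

\subsection{Mixed Hodge Structures}
We use the following results.
\begin{enumerate}
\item[(H1)] The cohomology of a pair of varieties has a functorial mixed Hodge structure, compatible with connecting homomorphisms. Morphisms are strict for $F$ and $W$. If $V$ is closed in a smooth variety $S$ of pure dimension $n$, then $H_c^k(V)\simeq H_{2n-k}(S,S\setminus V)(-n)$ \cite{del:71,pes:08}.
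\item[(H2)] Let $Z+\partial$ be a simple normal crossings divisor on a smooth projective variety $S$. The hypercohomology of $\Omega_S^{\ge p}(\log(Z+\partial))(-\partial)$ maps isomorphically onto $F^pH^\bullet(S\setminus Z,\partial\setminus Z)$ \cite{del:71,pes:08}.
\item[(H3)] Let $E$ be an effective divisor on a smooth projective variety $S$. The hypercohomology of the complex with terms $\Omega_S^p((p+1)E)$ maps onto $H^\bullet(S\setminus E)$ (Deligne and Dimca~\cite{ded:90}, see also~\cite[\S1.1]{dsw:09}; the reduced case implies the general one). If $S$ is a product of projective spaces and $E$ is ample, these terms are acyclic by Bott's theorem. So each class in $H^p(S\setminus E)$ is then represented by a closed global section of $\Omega_S^p((p+1)E)$.
\end{enumerate}

\subsection{Periods and Limits}\label{ss:limits}
Consider a smooth algebraic family of pairs as in (H2) over a dense open subset of the $t$-line. Its $m$-th de Rham cohomology is a $\C(t)$-vector space $T$ of some dimension $R$, with a connection and filtrations $F,W$. Let $\Psi$ be the $R$-dimensional space of flat multivalued families of relative $m$-th homology classes for small $t\ne0$. It carries the dual weight filtration $W_{-k-1}\Psi=(W_kT)^\perp$.

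By the regularity and monodromy theorems~\cite{del:70}, each period $\int_\gamma v$, where $\gamma\in\Psi$ and $v\in T$, is a finite sum of terms $t^\beta(\log t)^l\varphi(t)$ with $\beta\in\Q\cap[0,1)$, $l<R$, and $\varphi$ meromorphic at $0$. Its {\em order} is the least exponent of $t$ which occurs. There are such expansions at every point of $\proj^1$. The monodromy is a rational $R\times R$ matrix, so the denominators of the $\beta$ are at most $2R^2$. We write $\Psi=\bigoplus_\beta\Psi^\beta$ accordingly. On $\Psi^0$ the logarithm $N$ of the monodromy acts on periods as $2\pi i\,\partial/\partial(\log t)$.

The space $\Psi^0$ carries the {\em limit mixed Hodge structure}~\cite{stz:85}, which is dual to the one on the unipotent nearby cycles in the theory of mixed Hodge modules~\cite{sai:90}. Its filtrations are as follows.
\begin{enumerate}
\item[(L1)] Let $V^0\subseteq T\otimes\C((t))$ consist of the elements whose periods over all $\gamma\in\Psi$ have order $\ge0$. Then $\gamma\in\Psi^0$ lies in $F^{1-p}$ iff the constant term of $\int_\gamma v$ vanishes for all $v\in V^0\cap F^p$.
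\item[(L2)] The weight filtration is the monodromy filtration $M$ of $N$ relative to $W$. Its weights lie in $[-2m,0]$. With $W_k=W_k\Psi^0$ and $M_jW_k=M_j\cap W_k$ it satisfies
\begin{align*}
M_{k+i}W_k&=\{\gamma\in W_k\mid N^{i+1}\gamma\in M_{k-i-2}W_k\}&&(i\ge0),\\
M_{k-i}W_k&=M_{k-i}W_{k-1}+N^iM_{k+i}W_k&&(i>0),
\end{align*}
see \cite[(1.6.13)]{del:80} and \cite[\S1.1]{sai:90}. These formulas determine $M$ in $\Oh(m^2)$ steps, by ascending induction on $k$ and descending induction on $i$.
\end{enumerate}

\subsection{Perverse Sheaves}\label{ss:perverse}
A reference for this subsection is~\cite{dim:04}. If $j$ is the inclusion of a hypersurface complement into a smooth variety of dimension $k$, then $j_!\C[k]$ and $Rj_*\C[k]$ are perverse and dual to each other. By Artin's theorem, for an affine morphism $p$ the functor $Rp_*$ is right t-exact and $Rp_!$ is left t-exact. The Euler characteristic of a constructible complex is the same with and without compact supports, and it does not change under twisting by a local system of rank one.

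Let $c$ be a regular function and $i$ the inclusion of a fibre of $c$. The (shifted) vanishing cycle functor $\phi$ along this fibre preserves perversity and commutes with duality and proper direct images. If $\phi K=0$, then $i^*K\simeq i^!K[2]$. For a perverse sheaf $Q$ on a smooth curve,
\begin{equation}\label{eq:stalk}
-\chi(Q_c)=\mathrm{rk}\,Q-\dim\phi_cQ
\end{equation}
at each point $c$. In particular, if $\Lambda$ is the complement of two points in $\C$, then
\begin{equation}\label{eq:curve}
\chi(\Lambda,Q)=\mathrm{rk}\,Q+\sum_{c\in\Lambda}\dim\phi_cQ.
\end{equation}

\subsection{Computational Model and Parallel Linear Algebra}\label{ss:model}
As in~\cite{sch:12}, algorithms are uniform families of algebraic circuits over $\C$ with equality tests. Sequential and parallel time are size and depth. We say {\em efficiently} for ``in parallel time $(n\log d)^{\Oh(1)}$ and sequential time $d^{\Oh(n)}$''.

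By~\cite{ber:84,mul:87}, characteristic polynomials and ranks of matrices of size $d^{\Oh(n)}$ can be computed efficiently. Hence one can efficiently solve linear systems, select and extend bases, and compute kernels, images, sums and intersections. This remains true if the entries are polynomials of degree $d^{\Oh(n)}$ in a bounded number of indeterminates.

\section{Nondegenerate Pencils}\label{se:pencils}
\begin{definition}
A form $\Phi$ of bidegree $(d,1)$ is {\em nondegenerate} iff the forms $\theta_\nu\Phi$ have no common zero in $P$.
\end{definition}
In this case $Z:=\mZ(\Phi)$ meets each face transversally, so $Z+\partial$ has simple normal crossings on each $P_\sigma$. We first describe the two filtrations of $T_\sigma(\Phi)$. The next two lemmas are variants of results of Griffiths~\cite{gri:69} and Batyrev~\cite{bat:93}.

\begin{lemma}\label{lem:hodge}
If $\Phi$ is nondegenerate and $k\ge1$, then $A_k/\sum_\nu\theta_\nu A_{k-1}$ maps isomorphically onto $F^{m+1-k}T_\sigma(\Phi)$. For $k\ge m+1$ this is all of $T_\sigma(\Phi)$.
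\end{lemma}
\begin{proof}
For $p\in\Z$ let $\mP^p$ be the complex with terms $\Omega^q_\sigma((q-p+1)Z)$, $q\ge\max\{p,0\}$. The differentials of $\mP^p/\mP^{p+1}$ are nonzero multiples of the wedge product with $\ud\Phi/\Phi$. Along $Z$, the form $\ud\Phi$ is part of a local basis of $\Omega^1(\log\partial)$. So this quotient is exact except in degree $p$, where its cohomology is $\Omega^p(\log(Z+\partial))(-\partial)$. By descending induction on $p$, the complex in (H2) is quasi-isomorphic to $\mP^p$.

The terms of $\mP^p$ are sums of line bundles $\Oh(ld-a-1,l-b-1)$ with $l\ge1$, which are acyclic on $\proj^a\times\proj^b$. So its hypercohomology is computed by global sections. Now take $p=m+1-k$.
\end{proof}

Put $w(\sigma):=a+\min\{a,b+1\}$. This function is monotone on faces. For any $\tau\le\sigma$, composing the maps $\delta$ along a chain of facets gives a map $T_\tau\to T_\sigma$. By~\eqref{eq:delta} it is independent of the chain up to sign.

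\begin{lemma}\label{lem:weight}
If $\Phi$ is nondegenerate, then $W_kT_\sigma(\Phi)$ is the sum of the images of the $T_\tau(\Phi)$ with $\tau\le\sigma$ and $w(\tau)\le k$.
\end{lemma}
\begin{proof}
We claim that $H^m(U_\sigma)$ is pure of weight $w(\sigma)$. Write $\Phi=\sum_jy_jf_j$, and let $S\subseteq\proj^I=\proj^a$ be the zero set of the $f_j$, $j\in J$. Then $U_\sigma\to\proj^a\setminus S$ is a bundle of affine spaces. By nondegeneracy the $\ud f_j$ are linearly independent along $S$.

If $a\le b$, then $S=\emptyset$, and $H^{a+b}(\proj^a)$ vanishes unless $a=b$, when it has weight $2a$. If $a>b$, then $S$ is a smooth complete intersection of codimension $b+1$. The $(b+1)$-st power of the hyperplane class vanishes on $\proj^a\setminus S$, and so does $H^m(\proj^a)$, because $m>2b$. The Gysin sequence thus embeds $H^m(\proj^a\setminus S)$ into $H^{m-2b-1}(S)(-b-1)$, which has weight $m+1$. This proves the claim.

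By~\eqref{eq:facets} and induction on $m$, the weights of $T_\sigma$ are at most $w(\sigma)$, which settles the case $k\ge w(\sigma)$. For $k<w(\sigma)$, strictness gives $W_kT_\sigma=\sum_\tau\delta(W_kT_\tau)$, summed over the facets, and induction applies again.
\end{proof}

The form
$$G:=\sum_{i=0}^n\sum_{j=1}^s\frac{x_i^dy_j}{i+j}$$
is nondegenerate. Indeed, suppose that a common zero of the $\theta_\nu G$ has support $(I,J)$. Then $(x_i^d)_{i\in I}$ and $(y_j)_{j\in J}$ are nonzero vectors in the left and the right kernel of $(\frac1{i+j})_{i\in I,j\in J}$. But a Cauchy matrix has full rank.

From now on $\Phi$ is an {\em arbitrary} form of bidegree $(d,1)$, and
$$\Phi_t:=\Phi+tG.$$
Nondegeneracy is an open condition, so it holds for all but finitely many $t$. Define $\mA_k$ and $\mA$ like $A_k$ and $A$, with $\Phi_t$ in place of $\Phi$ and with coefficients in $\C[t]$. Then
$$\mH_\sigma:=\mA\Big/\sum_\nu\theta_\nu\mA$$
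is a module over the Weyl algebra $\mathcal D=\C[t]\langle\partial_t\rangle$, and $\mH_\sigma/t\mH_\sigma=T_\sigma(\Phi)$ by~\eqref{eq:top}. Formula~\eqref{eq:delta} defines maps $\delta\colon\mH_\tau\to\mH_\sigma$. They are $\mathcal D$-linear, since they do not depend on the choice of the lift $\tilde u$. We apply \S\ref{ss:limits} to $T=\mH_\sigma\otimes\C(t)$ and write $\Psi_\sigma$ for the space of flat families of cycles.

\begin{lemma}\label{lem:basis}
One can efficiently compute, for all faces $\sigma$, elements $e_1,\ldots,e_R$ of $\mA_{m+1}$ which form a basis of $\mH_\sigma\otimes\C(t)$ and contain a basis of each $F^p$. One can also efficiently compute the matrix $B$ with $\partial_te_i=\sum_jB_{ij}e_j$, the matrices of the maps $\delta$, and the coordinates of the monomial generators of $\mA_{m+2}$. For each $\sigma$, these rational functions have numerators and a common denominator of degree $d^{\Oh(n)}$.
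\end{lemma}
\begin{proof}
Ranks over $\C(t)$ agree with ranks at a general value of $t$, so Lemma~\ref{lem:hodge} holds over $\C(t)$. All elements in question lie in $\mA_{m+2}$. We may therefore work in $\mA_{m+2}/\sum_\nu\theta_\nu\mA_{m+1}$ and select the basis successively among the monomial generators of $\mA_1,\ldots,\mA_{m+1}$. The matrices involved have size $d^{\Oh(n)}$ and entries of degree $\Oh(n)$ in $t$. Now use \S\ref{ss:model} and Cramer's rule.
\end{proof}

Fix a common a priori bound $\Delta=d^{\Oh(n)}$ for these degrees, for $R$, and for the number of monomials of bidegree $((m+1)d,m+1)$. Put $L:=3(n+s)\Delta^3$. The {\em period vectors} $(\int_\gamma e_i)_i$, $\gamma\in\Psi_\sigma$, are the solutions of $\xi'=B\xi$. Let $\Pi$ be the matrix whose columns are the period vectors of a basis of $\Psi_\sigma$.

\begin{lemma}\label{lem:growth}
The entries of $\Pi$ and $\Pi^{-1}$ have order at least $-L$ at $t=0$.
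\end{lemma}
\begin{proof}
If $\Phi_t$ is nondegenerate, the Koszul complex of the $\theta_\nu\Phi_t$ is an exact complex of sheaves on $P_\sigma$. As $\Oh(ld,l)$ is acyclic for $l\ge0$, the $\theta_\nu\Phi_t$ then generate all forms of bidegree $((m+1)d,m+1)$. The matrix expressing this has entries linear in $t$. Let $\rho(t)\ne0$ be one of its maximal minors, so that $\deg\rho\le\Delta$. By Cramer's rule, $\rho(t)$ times any monomial of this bidegree is a combination of the $\theta_\nu\Phi_t$ with coefficients of degree at most $\Delta$ in $t$. Representing points by unit vectors $x,y$, we get
\begin{equation}\label{eq:loj}
|\rho(t)|\le C(1+|t|)^\Delta\max_\nu|\theta_\nu\Phi_t(x,y)|\qquad\text{on }P_\sigma,
\end{equation}
with $C$ independent of $t,x,y$.

At a critical point of $|\Phi_t|$ on a torus orbit with $\Phi_t\ne0$, the quotient $\theta_\nu\Phi_t/\Phi_t$ equals $d|x_i|^2$ for $z_\nu=x_i$ and $|y_j|^2$ for $z_\nu=y_j$. So $|\theta_\nu\Phi_t|\le d|\Phi_t|$ there. By~\eqref{eq:loj}, all nonzero critical values exceed $2\varepsilon(t)$, where
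$$\varepsilon(t):=|\rho(t)|\big/\big(3Cd(1+|t|)^\Delta\big).$$
By Thom's first isotopy lemma, for $\rho(t)\neq0$ the compact set $K_t:=\{|\Phi_t|\ge\varepsilon(t)\}$ is a deformation retract of $U_\sigma(\Phi_t)$, compatibly with the faces.

Let $t$ approach any $t_0\in\proj^1$ along a ray. By Hardt's theorem~\cite[\S9.3]{bcr:98} the family $(K_t,K_t\cap\partial)$ is eventually semialgebraically trivial. So each flat class is represented by a semialgebraic family of relative $m$-cycles in $K_t$. Their volumes are bounded by the Cauchy-Crofton formula. On $K_t$ the form $e_i\omega_\sigma$ has norm $\Oh(1+\varepsilon(t)^{-m-1})$. Hence all periods of the $e_i$ have order at least $-(m+1)\Delta$ at $t_0$. For $t_0=0$ this proves the claim about $\Pi$.

It also follows that $\det\Pi$ has order at least $-(m+1)\Delta^2$ at each point. This order is the residue of $\mathrm{tr}(B)\,\ud t$, a form with at most $\Delta+1$ poles. By the residue theorem, the order of $\det\Pi$ at $0$ is at most $2(m+1)\Delta^3$. Cramer's rule now gives the claim about $\Pi^{-1}$.
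\end{proof}

\section{Cohomology of Hypersurface Complements}
\subsection{Theory}
We keep the notation of \S\ref{se:pencils}. The module $\mH_\sigma$ need not be finitely generated over $\C[t]$. The next lemma replaces high pole orders by derivatives in $t$.

\begin{lemma}\label{lem:gen}
The image of $\mA_{m+2}$ generates $\mH_\sigma$ over $\mathcal D$.
\end{lemma}
\begin{proof}
We first show by induction on $m$ that
\begin{equation}\label{eq:span}
\mH_\sigma=\partial_t\mH_\sigma+\mathrm{im}\,\mA_{m+2}.
\end{equation}
Let $\mU:=(P_\sigma\times\C)\setminus\mZ(\Phi_t)$. The proof of~\eqref{eq:facets} works over $\C[t]$. It identifies $\mH_\sigma/\sum_\tau\delta\mH_\tau$ with the top de Rham cohomology of $\mU$ relative to the $t$-line. Hence $u\mapsto u\,\omega_\sigma\wedge\ud t$ induces
$$\mH_\sigma\Big/\Big(\partial_t\mH_\sigma+\sum_\tau\delta\mH_\tau\Big)\simeq H^{m+1}(\mU).$$
Now $\mU$ is the complement of an ample divisor in $P_\sigma\times\proj^1$. By (H3), the image of $\mA_{m+2}$ spans this quotient. By induction and~\eqref{eq:delta},
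$$\delta\mH_\tau\subseteq\partial_t\mH_\sigma+\delta(\mathrm{im}\,\mA^\tau_{m+1})\subseteq\partial_t\mH_\sigma+\mathrm{im}\,\mA^\sigma_{m+2}.$$
This proves~\eqref{eq:span}.

Let $Q$ be the quotient of $\mH_\sigma$ by the submodule generated by $\mA_{m+2}$. It is a $\C[t]$-torsion module by Lemma~\ref{lem:basis}. By Kashiwara's lemma it is a direct sum of modules $\mathcal D/\mathcal D(t-c)\simeq\C[\partial_t]$. The operator $\partial_t$ is not surjective on these, but it is surjective on $Q$ by~\eqref{eq:span}. Thus $Q=0$.
\end{proof}

A relative cycle in $U_\sigma(\Phi)$ is compact, so it lies in $U_\sigma(\Phi_t)$ for all small $t$. This defines a map
$$\kappa\colon T_\sigma(\Phi)^*=H_m(U_\sigma(\Phi),\partial U_\sigma(\Phi))\longrightarrow\Psi^0_\sigma.$$
Our algorithm rests on the following description of it.

\begin{theorem}\label{thm:spec}
For every $\Phi$, the map $\kappa$ is an injective morphism of mixed Hodge structures. Its image is
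$$\Gamma_\sigma:=\Big\{\gamma\in\Psi_\sigma\ \Big|\ \int_\gamma u\text{ is holomorphic at }t=0\text{ for all }u\in\mA_{m+2}\Big\}.$$
In particular, the filtrations of $T_\sigma(\Phi)^*$ are the restrictions to $\Gamma_\sigma$ of those in {\rm(L1)} and {\rm(L2)}.
\end{theorem}
\begin{proof}
For $u\in\mA$, the period $\int_{\kappa(\gamma_0)}u$ is holomorphic at $0$, and its value there is $\int_{\gamma_0}u|_{t=0}$. So $\kappa$ maps into $\Gamma_\sigma$, and it is injective by~\eqref{eq:top}.

Let $\gamma\in\Gamma_\sigma$. Integration over $\gamma$ is $\mathcal D$-linear, so by Lemma~\ref{lem:gen} the periods of all $u\in\mH_\sigma$ over $\gamma$ are holomorphic at $0$. Their values at $0$ define a linear form on $\mH_\sigma/t\mH_\sigma=T_\sigma(\Phi)$, that is, a homology class $\gamma_0$. All periods over $\gamma-\kappa(\gamma_0)$ vanish at $0$. As $\mH_\sigma$ is closed under $\partial_t$, so do all their derivatives. Hence $\gamma=\kappa(\gamma_0)$.

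For the Hodge structures we use mixed Hodge modules~\cite{sai:90}. They induce Deligne's structures on the cohomology of pairs~\cite{sai:00}. Let $K_0$ be the extension by zero to $P_\sigma$ of the constant sheaf on $P_\sigma\setminus\partial$, and let $K$ be its pullback to $P_\sigma\times\C$. Let $j$ and $j_0$ be the inclusions of $\mU$ and $U_\sigma(\Phi)$, and let $\psi$ denote unipotent nearby cycles at $t=0$. Since $\psi K=K_0$ and $\psi$ commutes with restriction to open sets, adjunction gives a morphism
$$\psi(Rj_*j^*K)\longrightarrow Rj_{0*}j_0^*K_0$$
of complexes of mixed Hodge modules. Apply $H^m(P_\sigma,-)$. As $P_\sigma$ is proper, the source becomes the limit structure $(\Psi_\sigma^0)^*$, and the target is $T_\sigma(\Phi)$. The resulting map restricts a class on a nearby fibre to the compact subsets of $U_\sigma(\Phi)$, so it is the transpose of $\kappa$. The last assertion follows from strictness.
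\end{proof}

\subsection{Computation}
For a facet $\tau$ of $\sigma$ let $\partial_{\sigma\tau}\colon\Psi_\sigma\to\Psi_\tau$ be the transpose of $\delta$. It takes the part of the boundary of a cycle which lies in $P_\tau$, so it commutes with $\kappa$.

\begin{proposition}\label{prop:top}
Given $\Phi$, one can efficiently compute bases of all spaces $\Gamma_\sigma$ and of their Hodge and weight filtrations, and the matrices of all maps $\partial_{\sigma\tau}\colon\Gamma_\sigma\to\Gamma_\tau$.
\end{proposition}
\begin{proof}
We treat all faces in parallel, starting from the data of Lemma~\ref{lem:basis}. If a period vector $\Pi c$ has order $>L$, then the constant vector $c$ has positive order by Lemma~\ref{lem:growth}, so $c=0$. Hence $\gamma$ is determined by the terms of order $\le L$ of its period vector. We represent $\gamma$ by the terms of order $\le L':=L+\Delta$.

{\em Step 1: the spaces $\Psi^\beta_\sigma$.} For each $\beta\in\Q\cap[0,1)$ with denominator at most $2\Delta^2$, consider the vectors $\xi$ whose entries are linear combinations of
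$$t^\mu(\log t)^l,\qquad\mu\in\beta+\Z,\quad-L\le\mu\le L'+2L+\Delta+1,\quad l<\Delta,$$
and for which $\xi'-B\xi$ has order $>L'+2L$. They form the solution space of a linear system of size $d^{\Oh(n)}$. This space contains the truncated period vectors of $\Psi_\sigma^\beta$, since $B$ has order $\ge-\Delta$.

Conversely, for any such $\xi$, the vector $(\Pi^{-1}\xi)'=\Pi^{-1}(\xi'-B\xi)$ has order $>L'+L$. Integrating, we find a constant vector $c$ such that $\xi-\Pi c$ has order $>L'$. The components of $c$ outside $\Psi^\beta_\sigma$ vanish by the first paragraph. So truncating the solution space at order $L'$ yields exactly $\Psi_\sigma^\beta$.

{\em Step 2: the maps and the spaces $\Gamma_\sigma$.} The coordinates in Lemma~\ref{lem:basis} have order $\ge-\Delta$. So we know, up to order $L$, the periods of the generators of $\mA_{m+2}$ and of the images under $\delta$ of the basis elements of the facets. The latter give the matrices of the $\partial_{\sigma\tau}$. Differentiation with respect to $\log t$ gives $N$ up to a scalar factor. The space $\Gamma_\sigma$ consists of those $\gamma\in\ker N\subseteq\Psi^0_\sigma$ for which the periods of the generators have no terms of negative order.

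{\em Step 3: the weight filtration.} By Lemma~\ref{lem:weight}, the space $W_{-k-1}\Psi_\sigma^0$ is the intersection of the kernels of the composite maps $\Psi^0_\sigma\to\Psi^0_\tau$ with $w(\tau)\le k$. From $W$ and $N$ we obtain $M$ by (L2), and we intersect it with $\Gamma_\sigma$.

{\em Step 4: the Hodge filtration.} By Lemma~\ref{lem:growth}, the coordinates $v_i$ of any $v=\sum_iv_ie_i\in V^0$ have order $\ge-L$. Their terms of order $>L$ contribute only terms of positive order to the periods. Thus in (L1) we may restrict to Laurent polynomials $v_i$ with exponents in $[-L,L]$. For these, $v\in F^p$ means that certain $v_i$ vanish. The condition $v\in V^0$ and the constant terms in (L1) are linear in $v$ and involve the period vectors only up to order $L$. This yields $F$ on $\Gamma_\sigma$.

Altogether these are $\Oh(n^2)$ rounds of linear algebra of size $d^{\Oh(n)}$.
\end{proof}

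\section{Patching Cohomologies}\label{se:patching}
Let $f_1,\ldots,f_s$ be forms of degree $d$, possibly zero, and put
$$X:=\mZ(f_1,\ldots,f_{2n}),\qquad Y:=\mZ(f_{2n+1},\ldots,f_s),\qquad\Phi:=\sum_jy_jf_j.$$
We use the Cayley trick. Let $U:=P\setminus\mZ(\Phi)$, and let $U'\subseteq U$ be defined by $y_j=0$ for $j>2n$. The projections $U\to\proj^n\setminus(X\cap Y)$ and $U'\to\proj^n\setminus X$ are bundles of affine spaces. So (H1) gives an isomorphism of mixed Hodge structures
\begin{equation}\label{eq:duality}
H^k_c(X\setminus Y)\simeq H_{2n-k}(U,U')(-n).
\end{equation}
Put $D_j:=\proj^n\setminus\mZ(f_j)$ and $D_J:=\bigcap_{j\in J}D_j$. We denote open inclusions by $\jmath$.

\begin{definition}
The coordinate hyperplanes are {\em generic} for $f_1,\ldots,f_s$ iff the base change map $(R\jmath_*\C_{D_J})|_{\proj^I}\to R\jmath_*\C_{D_J\cap\proj^I}$ is an isomorphism for each face $(I,J)$.
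\end{definition}

\begin{lemma}\label{lem:basic}
If the coordinate hyperplanes are generic, then $H^k(U_\sigma,\partial U_\sigma)=0$ for all faces $\sigma$ and all $k\ne\dim\sigma$.
\end{lemma}
\begin{proof}
The complex $R\Gamma(U_\sigma,\partial U_\sigma)$ is the total complex of the $R\Gamma(U_\tau)$, $\tau\le\sigma$, each shifted by the codimension of $\tau$. For $\tau=(I',J')$ the projection identifies $R\Gamma(U_\tau)$ with $R\Gamma(\proj^{I'}\cap\bigcup_{j\in J'}D_j)$. We use the Mayer-Vietoris sequence of constant sheaves extended by zero,
$$0\to\C_{D_J}\to\bigoplus_{j\in J}\C_{D_j}\to\bigoplus_{j<j'}\C_{D_j\cup D_{j'}}\to\cdots\to\C_{\bigcup_{j\in J}D_j}\to0.$$
It is exact: a nonzero stalk is the cochain complex of a simplex, either augmented or relative to a nonempty face. Taking the total complex over $J'$ first, we obtain
$$H^k(U_\sigma,\partial U_\sigma)\simeq H^{k-b}(D_J\cap\proj^I,D_J\cap\partial\proj^I),$$
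where $\partial\proj^I$ is the union of the coordinate hyperplanes of $\proj^I$. The right side vanishes for $k-b>a$, since $D_J\cap\proj^I$ is affine.

It is also computed by the total complex of the $R\Gamma(D_J\cap\proj^{I'})$. By genericity these equal $R\Gamma(\proj^{I'},K|_{\proj^{I'}})$, where $K:=R\jmath_*\C_{D_J\cap\proj^I}$. So the right side is $H_c^{k-b}(\proj^I\setminus\partial\proj^I,K)$. As $K[a]$ is perverse and the torus is affine, Artin's theorem shows that it vanishes for $k-b<a$.
\end{proof}

\begin{proposition}\label{prop:cohomology}
If the coordinate hyperplanes are generic for $f_1,\ldots,f_s$, one can efficiently compute $H^\bullet_c(X\setminus Y)$ with its Hodge and weight filtrations.
\end{proposition}
\begin{proof}
Let $U^k$ be the union of $U'$ and all $U_\sigma$ with $\dim\sigma\le k$. By excision, $H_\bullet(U^k,U^{k-1})$ is the direct sum of the $H_\bullet(U_\sigma,\partial U_\sigma)$ over the $k$-dimensional faces with $J\not\subseteq\{1,\ldots,2n\}$. By Lemma~\ref{lem:basic} it is concentrated in degree $k$. By Theorem~\ref{thm:spec} it is the direct sum $\Gamma_k$ of the corresponding spaces $\Gamma_\sigma$.

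As for a cell complex, it follows that $H_\bullet(U,U')$ is the homology of $\Gamma_\bullet$, whose differential has the components $\partial_{\sigma\tau}$. This identification is built from exact sequences of triples, so it respects mixed Hodge structures. Proposition~\ref{prop:top} computes $\Gamma_\bullet$ with both filtrations, and we take its homology with the induced filtrations. Now use~\eqref{eq:duality}. In particular,
\[h^{p,q}\big(H_c^k(X\setminus Y)\big)=h^{p-n,q-n}\big(H_{2n-k}(\Gamma_\bullet)\big).\qedhere\]
\end{proof}

\begin{remark}\label{rem:forms}
In the same way, the faces with $J\subseteq\{1,\ldots,2n\}$ compute $H^p(U')\simeq H^p(\proj^n\setminus X)$. By (H3) this group is spanned by the closed $p$-forms with denominator $\Phi^{p+1}$, which form a space of dimension $d^{\Oh(n)}$. The cellular cochain of such a form consists of its restrictions to the $p$-dimensional faces, and these lie in $A_{p+1}\omega_\sigma$. To pair a restriction with $\gamma\in\Gamma_\sigma$, lift it to $\mA_{p+1}$ and evaluate the period at $t=0$. So one can efficiently select closed forms on $U'$ whose classes are a basis.
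\end{remark}

The following example shows why the periods with $\beta\ne0$ are needed.

\begin{example}
Let $P_\sigma=\proj^1\times\proj^0$ and $\Phi=y(x_0+x_1)^2$. Any nondegenerate form can serve as $G$, and we take $y(x_0^2+x_1^2)$. Then $R=2$, and with $x=x_1/x_0$ the space $F^1$ is spanned by
$$e=\frac{\ud x}{(1+x)^2+t(1+x^2)}.$$
A basis of $\Psi_\sigma$ consists of the path $\gamma_1=[0,\infty]$ and a loop $\gamma_2$ around one pole. We have
$$\int_{\gamma_1}e=1+\Oh(t),\qquad\int_{\gamma_2}e=\pm\frac{\pi}{\sqrt{t(2+t)}}.$$
Hence $\Gamma_\sigma=\C\gamma_1$ and $V^0\cap F^1=t\,\C[[t]]e$. It follows that $F^1T_\sigma(\Phi)=0$, although $e$ specializes to a nonzero class with denominator $\Phi$. This is correct: $T_\sigma(\Phi)$ is the cohomology of an affine line relative to two points, and has type $(0,0)$.
\end{example}

\section{Reducing the Number of Equations}
Kronecker's reduction to $n+1$ equations needs generic choices. If we allow $2n$ equations, these can be replaced by algebraic relations of low degree, which are found by a dimension count and used as in Noether normalization.

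\begin{proposition}\label{prop:reduce}
Given $r\ge2$ forms of degree at most $d$ on $\proj^n$, one can compute $2n$ forms of degree $d$ with the same zero set in parallel time $(n\log d)^{\Oh(1)}\log r$ and sequential time $r\,d^{\Oh(n)}$.
\end{proposition}
\begin{proof}
First replace each form $f$ of degree $e<d$ by $x_0^{d-e}f,\ldots,x_n^{d-e}f$.

Now consider $2n+1$ forms $g_0,\ldots,g_{2n}$ of degree $d$, and put $k:=2nd$. Then
$$\binom{kd+n}{n}\le d^n\prod_{i=1}^n\frac{k+i}{i}<\prod_{i=1}^{2n}\frac{k+i}{i}=\binom{k+2n}{2n}=d^{\Oh(n)}.$$
So there is a form $Q\ne0$ of degree $k$ with $Q(g_0,\ldots,g_{2n})=0$, and linear algebra finds it efficiently. A nonzero polynomial of degree at most $k$ cannot vanish at all the $\binom{k+2n}{2n}$ points $c\in\Z_{\ge0}^{2n}$ with $\sum_ic_i\le k$. Testing them in parallel, we find $c$ with $Q(1,c)\ne0$. At a common zero of the forms $g_i-c_ig_0$, $1\le i\le2n$, we have $g_0^k\,Q(1,c)=0$. Hence these $2n$ forms have the same zero set as $g_0,\ldots,g_{2n}$.

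Repeating this $2n$ times, we efficiently replace $4n$ forms by $2n$. We split the input into blocks of $2n$ forms, padded with zeros, and merge the blocks along a binary tree.
\end{proof}

\section{Finding Generic Hyperplanes}
It remains to make the coordinate hyperplanes generic. Writing down an equation for the bad choices would be too expensive, since it could have about $d^{n^2}$ coefficients. We instead fix one parameter at a time so that certain Euler characteristics are maximal. The drop of the Euler characteristic in families is studied in~\cite{est:13,tew:24}. We compute it by counting critical points as in~\cite{huh:13}, with the deformation method of~\cite{can:90}. Throughout, $\Lambda$ is the complement of two integers in $\C$.

\begin{lemma}\label{lem:euler}
Let $g_1,\ldots,g_l\in\C[x_1,\ldots,x_k]$ have degree at most $2d$, where $k,l=\Oh(n)$, and put $S:=\Lambda^k\setminus\mZ(g_1\cdots g_l)$. Then $|\chi(S)|\le d^{\Oh(n)}$, and $\chi(S)$ can be computed efficiently.
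\end{lemma}
\begin{proof}
Add to the $g_j$ the $2k$ linear polynomials which define $\Lambda^k$. Then the $g_j$ embed $S$ as a closed subvariety of a torus. Take a smooth compactification of $S$ with simple normal crossings boundary. Along each boundary component some $g_j$ has nonzero order. So, with an indeterminate $\alpha$, the logarithmic form $\sum_j\alpha^j\,\ud g_j/g_j$ has nonzero residues and no zeros on the boundary. Its zero scheme is thus complete and affine, hence finite. Its length is the top Chern number of the logarithmic cotangent bundle, which is $(-1)^k\chi(S)$. This scheme is defined by
$$u_jg_j-1=0\quad(1\le j\le l),\qquad\sum_j\alpha^ju_j\frac{\partial g_j}{\partial x_i}=0\quad(1\le i\le k).$$
These are $q=k+l$ equations $h_i=0$ of degree less than $D:=2d+2$ in $q$ unknowns $w_i$. B\'ezout's theorem gives the bound.

The deformed system $tw_i^D+h_i=0$ has $D^q$ solutions in Puiseux series in $t$, counted with multiplicity. By conservation of number, the length in question is the number of solutions which stay bounded as $t\to0$. The monomials with all exponents $<D$ form a basis of the quotient algebra. One rewriting step $w_i^D\mapsto-h_i/t$ is a linear operator on the $d^{\Oh(n)}$-dimensional space of polynomials of degree $\le qD$, and its $qD$-th power gives normal forms. So we can efficiently compute the characteristic polynomial of multiplication by $\sum_i\eta^iw_i$, where $\eta$ is a new indeterminate.

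A root of this polynomial is bounded iff the corresponding solution is. Scale the polynomial by a power of $t$ so that it has order zero in $t$, and set $t=0$. The degree of the result is the number of bounded roots.
\end{proof}

The next lemma uses the generic twists of Gabber and Loeser~\cite{gal:96}.

\begin{lemma}\label{lem:twist}
\begin{enumerate}
\item[(i)] Let $S$ be a variety and $u\colon S\times\Lambda^k\to S\times(\proj^1)^k$ the inclusion. Given finitely many constructible complexes $K$ on $S\times\Lambda^k$, there is a local system $\mL$ of rank one on $\Lambda^k$ such that all maps $u_!(K\otimes\mL)\to Ru_*(K\otimes\mL)$ are isomorphisms. If $K$ is perverse and $p$ is the projection to $S$, then $Rp_!(K\otimes\mL)$ is perverse.
\item[(ii)] Every perverse sheaf $K\ne0$ on $\Lambda^k$ satisfies $\chi(\Lambda^k,K)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $k=1$. Over a puncture, the stalks of $Ru_*(K\otimes\mL)$ are shifted cones of $\lambda\mu-1$. Here $\lambda$ is the local monodromy of $\mL$, and $\mu$ is the monodromy on a stalk of the nearby cycles of $K$. By constructibility the maps $\mu$ have only finitely many eigenvalues. So these cones vanish for general $\mL$. For larger $k$, extend over one factor after the other. It follows that $Rp_!(K\otimes\mL)=Rp_*(K\otimes\mL)$, and Artin's theorem gives the last claim.

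(ii) We use induction on $k$, the case $k=0$ being trivial. Apply (i) to $p\colon\Lambda^{k-1}\times\Lambda\to\Lambda^{k-1}$. The perverse sheaf $Rp_!(K\otimes\mL)$ has the same Euler characteristic as $K$, so it suffices to show that it is nonzero. Take a general point of a component of the closure of $p(\mathrm{supp}\,K)$. By generic transversality, the restriction of $K$ to the fibre over this point is a shift of a nonzero perverse sheaf on $\Lambda$. By~\eqref{eq:curve}, the stalk of $Rp_!(K\otimes\mL)$ at this point has nonzero Euler characteristic.
\end{proof}

\begin{lemma}\label{lem:test}
Let $\jmath\colon O\to\C\times\C^k$ be the inclusion of a hypersurface complement, and let $O_c$ be its fibre over $c\in\C$. Put $e(c):=(-1)^k\chi(O_c\cap\Lambda^k)$, and let $e^*$ be the generic value of $e$. Then $e(c)\le e^*$ for all $c$, with equality for all but at most $|\chi(O\cap\Lambda^{k+1})|+2$ values. If $e(c)=e^*$, then $\phi_c(R\jmath_*\C)$ vanishes on $\{c\}\times\Lambda^k$.
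\end{lemma}
\begin{proof}
Let $K$ be the restriction of $\jmath_!\C[k+1]$ to $\C\times\Lambda^k$. Fix $c$, and choose $\mL$ by Lemma~\ref{lem:twist} for both $K$ and $\phi_cK$. Then $Q:=Rp_!(K\otimes\mL)$ is perverse on $\C$, and $\chi(Q_{c'})=-e(c')$ for all $c'$. By~\eqref{eq:stalk} we have $e^*=\mathrm{rk}\,Q$ and $e^*-e(c')=\dim\phi_{c'}Q\ge0$. Since $\chi(\Lambda,Q)=\pm\chi(O\cap\Lambda^{k+1})$, formula~\eqref{eq:curve} bounds the number of exceptions.

Suppose that $e(c)=e^*$, and put $E:=\phi_c(u_!(K\otimes\mL))$, a complex on $(\proj^1)^k$. By properness $R\Gamma(E)=\phi_cQ=0$. Moreover $u^*E=\phi_cK\otimes\mL$, so the composite
$$u_!u^*E\longrightarrow E\longrightarrow Ru_*u^*E$$
is an isomorphism. Hence $R\Gamma_c(\Lambda^k,\phi_cK\otimes\mL)$ is a direct summand of $R\Gamma(E)$, and it vanishes. Lemma~\ref{lem:twist}(ii) gives $\phi_cK=0$, and we conclude by duality.
\end{proof}

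\begin{proposition}\label{prop:generic}
Given forms $f_1,\ldots,f_s$ of degree $d$, one can efficiently compute a linear change of coordinates after which the coordinate hyperplanes are generic.
\end{proposition}
\begin{proof}
We use a torus translate of fixed hyperplanes, in the spirit of Kleiman's transversality theorem~\cite{kle:74}. Put $\ell_i:=\sum_{h=0}^nx_h/(i+h+1)$ for $0\le i\le n$. All minors of this Cauchy matrix are nonzero. Define
$$\mu(c,x):=(c_0\ell_0(x),\ldots,c_n\ell_n(x)).$$
For each $I$ the induced map $\mu_I\colon(\C^*)^{n+1}\times\proj^I\to\proj^n$ is smooth. Indeed, the forms $\ell_i$ which vanish at a point $x\in\proj^I$ are fewer than $|I|$, and they are linearly independent on $\proj^I$. The corresponding coordinates are moved by varying $x$, and the others by varying $c$. By smooth base change,
$$\mu_I^*R\jmath_*\C_{D_J}=R\jmath_*\C_{\mu_I^{-1}(D_J)}.$$
So it suffices to find $c\in(\C^*)^{n+1}$ such that, for all $(I,J)$, the direct image on the right commutes with restriction to $\{c\}\times\proj^I$. The coordinate hyperplanes are then generic for the forms $f_j(\mu(c,x))$.

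We choose $c_0,\ldots,c_n$ in turn, such that base change holds at each step. Suppose that $c_0,\ldots,c_{h-1}$ are fixed. For each $(I,J)$ and each standard chart of $\proj^I$, the conditions $f_j(\mu(c,x))\ne0$, $j\in J$, define an open set $O\subseteq\C\times\C^k$. Here the first coordinate is $c_h$, and the other $k\le2n$ coordinates are $c_{h+1},\ldots,c_n$ and those of the chart. The defining polynomials have degree at most $2d$.

The $k+1$ sets $\Lambda_i^k$, where $\Lambda_i:=\C\setminus\{2i,2i+1\}$ and $0\le i\le k$, cover $\C^k$. Consider the $2^{\Oh(n)}$ functions $e$ of Lemma~\ref{lem:test} which belong to all pairs $(O,\Lambda_i)$. By Lemmas~\ref{lem:euler} and~\ref{lem:test}, they all attain their maxima simultaneously outside a set of at most $C=d^{\Oh(n)}$ values. We evaluate their sum at $1,\ldots,C+1$ in parallel and let $c_h$ be a value where it is largest. Then each summand is maximal at $c_h$. So $\phi_{c_h}(R\jmath_*\C_O)=0$ on all of $\C^k$. For the inclusion $i$ of the fibre it follows that
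$$i^*R\jmath_*\C_O\simeq i^!R\jmath_*\C_O[2]\simeq R\jmath_*\C_{O_{c_h}}.$$
Thus the left side is the direct image of its restriction to $O_{c_h}$, which is the required base change. Each of the $n+1$ steps is efficient by Lemma~\ref{lem:euler}.
\end{proof}

To prove Theorem~\ref{thm:main}, apply Proposition~\ref{prop:reduce} to the equations of $X$ and to those of $Y$, change coordinates by Proposition~\ref{prop:generic}, and conclude by Proposition~\ref{prop:cohomology}.

\end{document}
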